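\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Ad}{\mathbb{A}^\dagger}
\newcommand{\Bd}{\mathbb{B}^\dagger}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Dd}{\mathbb{D}^\dagger}
\newcommand{\DdR}{\mathbb{D}_{\mathrm{dR}}}
\newcommand{\Dcris}{\mathbb{D}_{\mathrm{cris}}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HIw}{H^1_{\mathrm{Iw}}}
\newcommand{\col}{\mathrm{Col}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Gal}{\operatorname{Gal}}
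\newcommand{\Res}{\operatorname{Res}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[Iwasawa cohomology as a $(\varphi,\Gamma)$-module]{Integral Iwasawa theory for arbitrary reduction: Iwasawa cohomology as a $(\varphi,\Gamma)$-module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $T$ a lattice in a de Rham representation with Hodge--Tate weights $0$ and $1$, such as the Tate module of any abelian variety over any $p$-adic field. We prove that, near the boundary of weight space, the cyclotomic Iwasawa cohomology of $T$ is canonically and integrally isomorphic to the overconvergent $(\varphi,\Gamma)$-module of $T$. The Iwasawa variable becomes the variable $\pi$, and the Bloch--Kato dual exponential becomes the Hodge--Tate map. This gives bounded Coleman maps, with an exact interpolation formula, under no hypothesis on ramification, reduction or slopes. We deduce that the Galois module of cyclotomic points of a formal group of finite height over $\Zp$ determines that formal group over $\cO_{\Cp}$. We also attach a bounded $p$-adic $L$-function to every elliptic curve over $\QQ$, and show that its twisted $L$-values in consecutive layers satisfy a linear recurrence. At a potentially supersingular prime, these values generate the $(\varphi,\Gamma)$-module of the curve.
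\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is an odd prime. Let $T$ be the $p$-adic Tate module of an abelian variety over a finite extension of $\Qp$. The basic local problem of integral Iwasawa theory is to encode the dual exponentials of a norm-compatible family of cohomology classes of $T$ by \emph{bounded} power series.

For elliptic curves with good supersingular reduction, this is the theory of Pollack \cite{Po}, Kobayashi \cite{Ko} and Sprung \cite{Sp}. Lei, Loeffler and Zerbes \cite{LLZ} extended it by means of Wach modules. B\"uy\"ukboduk and Lei \cite{BL} gave an explicit version for supersingular abelian varieties. These constructions factor Perrin-Riou's regulator \cite{PR} through an auxiliary logarithmic matrix, and they need $T$ to be crystalline over an unramified field. Some other cases have been studied, for example potentially ordinary elliptic curves \cite{De} and elliptic curves with complex multiplication \cite{FL}. For a general de Rham representation, Rodrigues Jacinto \cite{RJ} constructed a regulator on a union of discs around the characters of large conductor. His construction proceeds one disc at a time and does not produce a bounded function.

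We show that a single statement covers every abelian variety: near the boundary of weight space, the Iwasawa cohomology of $T$ \emph{is} the $(\varphi,\Gamma)$-module of $T$. This differs from Fontaine's isomorphism $\HIw(T)\cong\DD(T)^{\psi=1}$. There a generator of the cyclotomic Galois group acts through $\Gamma$; here it acts as multiplication by $1+\pi$. In particular, Iwasawa cohomology acquires a Frobenius operator that relates consecutive layers of the tower. We use this to
\begin{itemize}
\item construct canonical integral Coleman maps for all abelian varieties over all $p$-adic fields (Theorem~\ref{thm:A});
\item prove an analogue of Tate's full faithfulness theorem in which the Tate module is replaced by the group of cyclotomic points (Theorem~\ref{thm:B});
\item construct bounded $p$-adic $L$-functions for all elliptic curves over $\QQ$, and recover the local Galois representation from twisted $L$-values in the potentially supersingular case (Theorem~\ref{thm:C}).
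\end{itemize}
Our interpolation formulae concern characters of sufficiently large conductor. We do not prove the global reciprocity conjecture or the main conjecture discussed in \cite{BL}.

\subsection{Setup and notation}
Fix primitive $p^n$-th roots of unity $\zeta_n$ with $\zeta_{n+1}^p=\zeta_n$. Put $\QQ_{p,n}=\Qp(\zeta_n)$ and $G_n=\Gal(\QQ_{p,n}/\Qp)$. The cyclotomic character has Hodge--Tate weight $1$. Let $T$ be a free $\Zp$-module of rank $d$ with a continuous action of $G_{\Qp}$, and let $V=T[1/p]$. Our only hypothesis is the following.
\begin{itemize}
\item[(H.dR)] $V$ is de Rham and its Hodge--Tate weights lie in $\{0,1\}$.
\end{itemize}
This condition is preserved by induction and by direct sums. By Shapiro's lemma, our results therefore apply over any finite extension of $\Qp$, and semi-locally over any number field.

\subsubsection{Iwasawa algebras}
Let $\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)$, write $\sigma_a\in\Gamma$ for the element corresponding to $a\in\Zp^\times$, and put $\Lambda=\Zp[[\Gamma]]$. Define
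\[
\ell:\Zp^\times\longrightarrow\Zp,\qquad \ell(a)=p^{-1}\log a .
\]
Let $\eta$ be a $\Zp^\times$-valued Dirichlet character modulo $p$. We identify the isotypic component $\Lambda^\eta$ with $\Zp[[\pi]]$ by $\sigma_a\mapsto\eta(a)(1+\pi)^{\ell(a)}$. For $n\ge1$, the point $\pi=\zeta_n-1$ corresponds to the character
\[
\theta_{\eta,n}(a)=\eta(a)\zeta_n^{\ell(a)}
\]
of conductor $p^{n+1}$. Every character of that conductor is Galois conjugate to some $\theta_{\eta,n}$.

Let $\HIw(T)=\varprojlim H^1(\QQ_{p,n},T)$. For $z=(z_n)\in\HIw(T)$ and $\theta=\theta_{\eta,n}$, put
\[
\cE_{\eta,n}(z)=\frac{p^{n+1}}{\tau(\theta^{-1})}\sum_{\sigma\in G_{n+1}}\theta^{-1}(\sigma)\,\sigma(\exp^*z_{n+1})\in\QQ_{p,n+1}\otimes\Fil^0\DdR(V).
\]
Here $\tau(\theta^{-1})=\sum_b\theta^{-1}(b)\zeta_{n+1}^b$ is the Gauss sum.

\subsubsection{Overconvergent series}
Let $\Ad$ be the ring of series $\sum_{k\in\ZZ}c_k\pi^k$, with $c_k\in\Zp$, that converge on some annulus $r\le|\pi|<1$. It is a discrete valuation ring with uniformizer $p$ and residue field $\mathbb F_p((\pi))$, and it is flat over $\Zp[[\pi]]$. Put $\Bd=\Ad[1/p]$ and $t=\log(1+\pi)$.

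Let $\Dd(T)$ be the overconvergent $(\varphi,\Gamma)$-module of $T$, which is free of rank $d$ over $\Ad$. For $x\in\Dd(V)$ and $n$ large, specialization at $\pi=\zeta_n-1$ gives an element $\vartheta_n(x)\in\Cp\otimes V$. We write
\[
\ev_n(x)\in\QQ_{p,n}\otimes\Fil^0\DdR(V)
\]
for its image under the Hodge--Tate projection, whose kernel is the weight one part of $\Cp\otimes V$. These maps are recalled in \S\ref{S:recall}.

\subsection{Statements of the results}

\begin{theorem}[\S\ref{S:coleman} below]\label{thm:A}
Assume \textup{(H.dR)}. For each $\eta$ there is a canonical $\Zp[[\pi]]$-linear map
\[
\col_T^\eta:\HIw(T)^\eta\longrightarrow\Dd(T),
\]
functorial in $T$, with the following properties.
\begin{itemize}
\item[(i)] It induces an isomorphism $\Ad\otimes_{\Zp[[\pi]]}\HIw(T)^\eta\cong\Dd(T)$.
\item[(ii)] For all $n$ sufficiently large in terms of $T$, and all $z\in\HIw(T)^\eta$,
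\[
\ev_n\bigl(\col_T^\eta(z)\bigr)=\cE_{\eta,n}(z).
\]
\end{itemize}
\end{theorem}

In Appendix~\ref{app} we show that the signed Coleman maps of \cite{BL} over $\Qp$ are the coordinates of $\col_T^\eta$ in a particular basis. We also show that the restriction on the weights is necessary for this identification.

Next let $K/\Qp$ be finite, and let $\cF$ be a commutative formal Lie group of finite height over $\cO_K$. Let $\mathfrak m_n$ be the radical of the ring of integers of $K\otimes\QQ_{p,n}$, and put
\[
M(\cF)=\Bigl(\bigcup_n\cF(\mathfrak m_n)\Bigr)\Big/\text{torsion},\qquad
\cF_{\Cp}=\prod_{K\hookrightarrow\Cp}\cF\otimes_{\cO_K}\cO_{\Cp}.
\]
The $\Gamma$-module $M(\cF)\otimes\Qp$ depends only on the dimension of $\cF$. The integral structure retains much more. If $\cG$ is a second such formal group, we let $\sigma\in\Gamma$ act on $\Hom_\Gamma(M(\cF),M(\cG))$ by $u\mapsto u\circ\sigma^{-1}$.

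\begin{theorem}[\S\ref{S:formal} below]\label{thm:B}\leavevmode
\begin{itemize}
\item[(i)] For each $\eta$ there is a natural injection
\[
\Ad\otimes_{\Zp[[\pi]]}\Hom_\Gamma\bigl(M(\cF),M(\cG)\bigr)^\eta\hookrightarrow\Dd\bigl(\Hom(\cF_{\Cp},\cG_{\Cp})\bigr).
\]
It is an isomorphism if $K/\Qp$ is unramified.
\item[(ii)] If $M(\cF)$ and $M(\cG)$ are isomorphic $\Zp[\Gamma]$-modules, then $\cF_{\Cp}\cong\cG_{\Cp}$.
\end{itemize}
\end{theorem}

Part (ii) is in the spirit of Sen's work \cite{Se} on recovering extensions of local fields from the Galois module structure of their rings of integers.

Finally, let $E/\QQ$ be an elliptic curve with N\'eron differential $\omega$ and periods $\Omega^\pm$. Fix complex and $p$-adic embeddings of $\overline\QQ$, fix $\eta$, and put
\[
a_n=\frac{p^{n+1}}{\tau(\theta_{\eta,n}^{-1})}\cdot\frac{L(E,\theta_{\eta,n}^{-1},1)}{\Omega^{\eta(-1)}}\in\QQ_{p,n}.
\]
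We regard $\mathbf a=(a_n)$ as an element of $\mathcal S=\prod_n\QQ_{p,n}\big/\bigoplus_n\QQ_{p,n}$. On $\mathcal S$, a series $f\in\Bd$ acts as multiplication by $(f(\zeta_n-1))_n$, the group $\Gamma$ acts termwise, and $\varphi$ acts as the shift $(\varphi\mathbf b)_n=b_{n-1}$.

\begin{theorem}[\S\ref{S:L} below]\label{thm:C}
Let $E/\QQ$ have arbitrary reduction at $p$, and let $V=V_p(E)$.
\begin{itemize}
\item[(i)] There is an element $L_p^\eta(E)\in\Dd(V)$ with $\ev_n(L_p^\eta(E))=a_n\,\omega$ for all large $n$.
\item[(ii)] There are $u,v\in\Bd$ such that, for all large $n$,
\[
a_n=u(\zeta_n-1)\,a_{n-1}+v(\zeta_n-1)\,a_{n-2}.
\]
\item[(iii)] Suppose that $E$ is potentially supersingular at $p$. Then $L_p^\eta(E)$ is unique, and the $(\varphi,\Gamma)$-module over $\Bd$ generated by $\mathbf a$ in $\mathcal S$ is isomorphic to $\Dd(V)$.
\end{itemize}
\end{theorem}

This includes the supercuspidal case, where no twist of $E$ has finite slope at $p$.

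\begin{remark}
Here is the idea of the proof of Theorem~\ref{thm:A}. Following Colmez, think of the elements of $\DD(T)$ as measures on $\Zp$. The Mellin transform is then the direct image under $\ell$. Colmez \cite[Chapter~V]{Co2} defined direct images under local diffeomorphisms as limits of piecewise affine approximations. These limits exist in $\DD(T)$, whose elements cannot in general be evaluated at $\zeta_n-1$.

Our observation is that, under (H.dR), \emph{all} analytic vector fields on $\Zp$ act on the $(\varphi,\Gamma)$-module over closed annuli. This lets us correct the affine approximation exactly, one annulus at a time. Frobenius carries each of these annuli to a fixed one, on which the corrections tend to the identity. Boundedness and integrality follow from this. Our use of analytic functions of Berger's connection follows \cite{RJ}.
\end{remark}

\section{Construction of Coleman maps}

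We assume (H.dR) throughout this section.

\subsection{Overconvergent $(\varphi,\Gamma)$-modules}\label{S:recall}
We use the following standard facts. The first two do not need (H.dR).

\begin{itemize}
\item[(F1)] \cite{CC1} The module $\Dd(T)$ has commuting semilinear actions of $\varphi$ and $\Gamma$, and the matrix of $\varphi$ is invertible over $\Ad$. Its $p$-adic completion is Fontaine's module $\DD(T)$. The functor $\Dd$ is exact and commutes with tensor products and $\Hom$.

\item[(F2)] \cite[II.1.3, III.3.2]{CC2} There is a $\Lambda$-linear isomorphism $\HIw(T)\cong\DD(T)^{\psi=1}$, which we treat as an identification. The elements of this module lie in $\Dd(T)$ and converge on a common annulus. Each $\HIw(T)^\eta$ is finitely generated of rank $d$ over $\Zp[[\pi]]$ \cite[\S3.2]{PR}.

\item[(F3)] \cite[\S5]{Be1} For $n$ large there is a $\Gamma$-equivariant map $\iota_n$, semilinear over $\pi\mapsto\zeta_ne^{t/p^n}-1$, that identifies the completion of $\Dd(V)$ at $\zeta_n-1$ with $\Fil^0(\QQ_{p,n}((t))\otimes\DdR(V))$. It satisfies $\iota_{n+1}\circ\varphi=\iota_n$. Under (H.dR), this lattice equals
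\begin{equation}\label{eq:lattice}
\QQ_{p,n}[[t]]\otimes\Fil^0\DdR(V)+t\,\QQ_{p,n}[[t]]\otimes\DdR(V),
\end{equation}
and $\ev_n(x)$ is the constant term of $\iota_n(x)$.

\item[(F4)] \cite[IV.2.1]{CC2} For $n$ large in terms of $T$, we have $\ev_n(z)=p^n\exp^*(z_n)$ for all $z\in\HIw(T)$.
\end{itemize}

Fix a basis of $\Dd(T)$. Let $|\cdot|_\rho$ be the Gauss norm of radius $\rho$, extended to vectors and matrices by taking the maximum of the entries. Let $|\cdot|$ be the $p$-adic norm on $\Dd(V)$ with unit ball $\Dd(T)$. Then $|x|_\rho\to|x|$ as $\rho\to1$.

Put $\rho_n=|\zeta_n-1|$, so that $\rho_{n+1}^p=\rho_n$. Let $R_n$ be the ring of analytic functions on the annulus $\rho_n\le|\pi|\le\rho_{n+1}$. Let $D_n$ be the free $R_n$-module on our basis, with the supremum norm $\|\cdot\|$.

Suppose that a series $f$ has coefficients in $\Zp$ and satisfies $|f|_r\le r^{-c}$, with $c\ge0$. Then $|f|_\rho\le\rho^{-c}$ for all $\rho\in[r,1)$. Since $\Gamma$ is compact, we may therefore choose $n_0\ge2$ and $c\ge0$ such that the matrices of $\varphi$, of all the $\sigma_a$, and their inverses, have Gauss norm at most $\rho^{-c}$ for $\rho\in[\rho_{n_0},1)$. We take $n_0$ large enough that (F2)--(F4) apply from level $n_0$ onwards.

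\begin{lemma}\label{lem:decomp}
Let $n\ge n_0$ and $m\ge0$, and let $S\subset\Zp$ be a system of representatives modulo $p^m$. Every $x\in D_{n+m}$ can be written uniquely as
\[
x=\sum_{i\in S}(1+\pi)^i\varphi^m(x_i),\qquad x_i\in D_n,
\]
and
\[
\rho_n^{c+1}\max_i\|x_i\|\le\|x\|\le\rho_n^{-c}\max_i\|x_i\|.
\]
Moreover, each $\sigma_a$ has operator norm at most $\rho_n^{-c}$ on $D_n$.
\end{lemma}

\begin{proof}
The ring $R_{n+m}$ is free over $\varphi^m(R_n)$, with basis $\pi^j$ for $0\le j<p^m$. Let $\rho\in[\rho_{n+m},\rho_{n+m+1}]$. The term $\pi^{p^m}$ of $\varphi^m(\pi)$ is strictly dominant for $|\cdot|_\rho$. Hence
\[
\Bigl|\sum_j\pi^j\varphi^m(f_j)\Bigr|_\rho=\max_j\rho^j|f_j|_{\rho^{p^m}},
\]
and $\rho_n\le\rho^j\le1$. The bases $(\pi^j)$ and $((1+\pi)^j)$ differ by a matrix in $\mathrm{GL}_{p^m}(\ZZ)$. Changing the representatives multiplies each coefficient by a power of $1+\pi$, which preserves its norm. This proves the estimate for scalars, with $c=0$.

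Let $Q$ be the matrix of $\varphi$. The matrix of $\varphi^m$ is $Q\varphi(Q)\cdots\varphi^{m-1}(Q)$. Both it and its inverse have Gauss norm at most $\rho^{-c(1+p+\dots+p^{m-1})}\le\rho_n^{-c}$. The estimate for $D_{n+m}$ follows. The last assertion holds because $\sigma_a$ is an isometry of $R_n$.
\end{proof}

Since $\rho_n\to1$, we may fix $\nu\ge n_0$ such that
\begin{equation}\label{eq:kappa}
\kappa:=\rho_\nu^{-(3c+1)}<p .
\end{equation}

\subsection{The connection and its moments}
The operator $\nabla=\lim_{a\to1}(\sigma_a-1)/(a-1)$ is bounded on $D_\nu$. It satisfies the Leibniz rule over $t(1+\pi)\frac{d}{d\pi}$; see \cite[\S\S4.1, 5.1]{Be1}. Following Berger, put
\[
N=\bigl\{x\in D_\nu[1/t]:\ \iota_k(x)\in\QQ_{p,k}[[t]]\otimes\DdR(V)\text{ for }k=\nu,\nu+1\bigr\}.
\]
The zeros of $t$ on the annulus are simple, and they are the conjugates of $\zeta_\nu-1$ and $\zeta_{\nu+1}-1$. So \eqref{eq:lattice} gives
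\begin{equation}\label{eq:sandwich}
tN\subset D_\nu\subset N .
\end{equation}
Thus $N$ is a finite $R_\nu$-module, hence a Banach space. Put $\partial=t^{-1}\nabla$. We have $\iota_k\circ\partial=p^k\frac{d}{dt}\circ\iota_k$, so $\partial$ preserves $N$. It is continuous from $t^{-1}D_\nu$ to $t^{-2}D_\nu$, and $N$ is closed in both. Hence $\partial$ is bounded on $N$. Fix an integer $h\ge0$ with $\|\partial\|\le p^h$. Then $F(\partial)$ is defined on $N$ for every $F$ in the Tate algebra $\Qp\langle p^hy\rangle$, and $\|F(\partial)\|\le\|F\|$.

\begin{defn}
Let $x$ be an element with $\iota_k(x)\in\QQ_{p,k}[[t]]\otimes\DdR(V)$. Its \emph{moments at level $k$} are
\[
\langle x,P\rangle_k=\Bigl(P\bigl(p^k\tfrac{d}{dt}\bigr)\iota_k(x)\Bigr)\Big|_{t=0},\qquad P\in\Qp[y].
\]
\end{defn}

The moments at level $k$ determine the Taylor expansion of $x$ at $\zeta_k-1$. A Laurent series that converges on a circle is determined by its Taylor expansion at one point of that circle. So an element of $D_{k-1}$ and an element of $D_k$ with the same moments at level $k$ are given by the same Laurent series. The following rules are immediate from the definition:
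\begin{equation}\label{eq:rules}
\begin{aligned}
\langle(1+\pi)^ax,P\rangle_k&=\zeta_k^a\langle x,P(y+a)\rangle_k, &\quad
\langle\varphi x,P\rangle_{k+1}&=\langle x,P(py)\rangle_k,\\
\langle\sigma_ax,P\rangle_k&=\sigma_a\langle x,P(ay)\rangle_k, &
\langle tx,P\rangle_k&=\langle x,P'\rangle_k .
\end{aligned}
\end{equation}
For $x\in N$ and $k\in\{\nu,\nu+1\}$ we have $\langle x,P\rangle_k=\langle P(\partial)x,1\rangle_k$. So in this case $\langle x,\cdot\rangle_k$ extends continuously to $\Qp\langle p^hy\rangle$.

Now let $x\in\Dd(V)^{\psi=0}$. In the rest of this section, ``large'' means large in terms of $T$ and of an annulus on which $x$ converges. For $m$ large, let $S_m\subset\Zp^\times$ be a system of representatives of $(\ZZ/p^m)^\times$. Since $\psi(x)=0$, Lemma~\ref{lem:decomp} gives
\begin{equation}\label{eq:x}
x=\sum_{i\in S_m}(1+\pi)^i\varphi^m(x_i)\quad\text{in }D_{\nu+m},\qquad x_i\in D_\nu .
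\end{equation}
The sum of the terms with $i\equiv a\bmod p$ is $\Res_ax:=(1+\pi)^a\varphi\psi((1+\pi)^{-a}x)$. It does not depend on $m$ or on $S_m$.

Let $\mathcal A$ be the Banach algebra of functions on $\Zp^\times$ that are given on each class $a+p\Zp$ by an element of $\Qp\langle(y-a)/p\rangle$. It contains $\ell$.

\begin{lemma}\label{lem:moments}
For $n$ large, there is a unique continuous linear map $\langle x,\cdot\rangle_n$ on $\mathcal A$ that sends $\mathbf 1_{a+p\Zp}P$ to $\langle\Res_ax,P\rangle_n$ for all $a\in\Zp^\times$ and $P\in\Qp[y]$. If $n=k+m$ with $k\in\{\nu,\nu+1\}$, then
\[
\langle x,F\rangle_n=\sum_{i\in S_m}\zeta_n^i\,\langle x_i,F(i+p^my)\rangle_k .
\]
\end{lemma}

\begin{proof}
For $m>h$, the map $F\mapsto F(i+p^my)$ is continuous from $\mathcal A$ to $\Qp\langle p^hy\rangle$. So the right-hand side is continuous in $F$. By \eqref{eq:rules}, it takes the prescribed values on the functions $\mathbf 1_{a+p\Zp}P$. These functions span a dense subspace of $\mathcal A$.
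\end{proof}

We also need the usual localization of Gauss sums.

\begin{lemma}\label{lem:gauss}
Let $\theta=\theta_{\eta,n}$ and write $n+1=k+m$ with $1\le k\le m$. For $i\in\Zp^\times$ and $v\in\QQ_{p,k}\otimes\DdR(V)$, we have
\[
\sum_{b\in(\ZZ/p^{n+1})^\times}\theta^{-1}(b)\,\sigma_b(\zeta_{n+1}^iv)=\tau(\theta^{-1})\,\theta(i)\,\sigma_i^{-1}(v).
\]
\end{lemma}

\begin{proof}
Replacing $b$ by $b/i$ reduces us to the case $i=1$. Since $2m\ge n+1$, we have $\theta(1+p^mw)=\zeta_k^w$. Replacing $b$ by $b(1+p^mw)$ therefore multiplies the summand by $\zeta_k^{(b-1)w}$. On averaging over $w$, only the terms with $b\equiv1\bmod p^k$ remain. For these, $\sigma_bv=v$. The same averaging applied to $\tau(\theta^{-1})$ gives the result.
\end{proof}

\subsection{The Mellin transform}

\begin{proposition}\label{prop:mellin}
Let $x\in\Dd(V)^{\psi=0}$. There is a unique $\fM_\eta(x)\in\Dd(V)$ such that, for all large $n$ and all $P\in\Qp[y]$,
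\begin{equation}\label{eq:mellin}
\langle\fM_\eta(x),P\rangle_n=\frac1{\tau(\theta^{-1})}\sum_{\sigma\in G_{n+1}}\theta^{-1}(\sigma)\,\sigma\langle x,P\circ\ell\rangle_{n+1},\qquad\theta=\theta_{\eta,n}.
\end{equation}
It has the following properties.
\begin{itemize}
\item[(a)] $\fM_\eta(\sigma_ax)=\eta(a)(1+\pi)^{\ell(a)}\fM_\eta(x)$ for all $a\in\Zp^\times$.
\item[(b)] If $x$ is $\eta$-isotypic, then $|\fM_\eta(x)|=|x|$.
\end{itemize}
\end{proposition}

\begin{proof}
Uniqueness holds because an element is determined by its moments. Write $n+1=k+m$ with $k\in\{\nu,\nu+1\}$. By Lemmas~\ref{lem:moments} and~\ref{lem:gauss}, the right-hand side of \eqref{eq:mellin} equals
\begin{equation}\label{eq:local}
\sum_{i\in S_m}\theta(i)\,\sigma_i^{-1}\bigl\langle x_i,P(\ell(i+p^my))\bigr\rangle_k ,
\end{equation}
for either choice of $k$ and any choice of $S_m$.

\emph{Step 1: the correction operators.} For $i\in\Zp^\times$, write
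\[
\ell(i+p^my)=\ell(i)+p^{m-1}i^{-1}\bigl(y+u_{i,m}(y)\bigr),\qquad
u_{i,m}(y)=\sum_{j\ge2}\Bigl(\frac{-p^m}{i}\Bigr)^{j-1}\frac{y^j}{j}.
\]
As $m\to\infty$, the series $u_{i,m}$ tends to $0$ in $\Qp\langle p^hy\rangle$, uniformly in $i$. For $m$ large we may therefore define a bounded operator on $N$ by
\[
U_{i,m}=\sum_{j\ge0}\frac{t^j}{j!}\,u_{i,m}(\partial)^j .
\]
The operator $U_{i,m}-1$ is $t$ times an operator on $N$ whose norm tends to $0$, uniformly in $i$. By \eqref{eq:sandwich}, it follows that $U_{i,m}$ preserves $D_\nu$ and is an isometry of $D_\nu$ for $m$ large. This is the step that needs the weights to lie in $\{0,1\}$.

For $w\in D_\nu$, the last rule in \eqref{eq:rules} and Taylor's formula give
\begin{equation}\label{eq:U}
\langle U_{i,m}w,P\rangle_k=\sum_j\Bigl\langle w,\frac{P^{(j)}u_{i,m}^j}{j!}\Bigr\rangle_k=\bigl\langle w,P(y+u_{i,m}(y))\bigr\rangle_k .
\end{equation}

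\emph{Step 2: gluing.} With the $x_i$ as in \eqref{eq:x}, put
\begin{equation}\label{eq:w}
w_m=\sum_{i\in S_m}\eta(i)(1+\pi)^{\ell(i)}\varphi^{m-1}\bigl(\sigma_i^{-1}U_{i,m}x_i\bigr)\in D_{\nu+m-1}.
\end{equation}
Let $k\in\{\nu,\nu+1\}$ and $n=k+m-1$. By \eqref{eq:rules},
\[
\langle w_m,P\rangle_n=\sum_{i\in S_m}\theta(i)\,\sigma_i^{-1}\bigl\langle U_{i,m}x_i,P(\ell(i)+p^{m-1}i^{-1}y)\bigr\rangle_k .
\]
By \eqref{eq:U}, this equals \eqref{eq:local}. So $w_m$ has the moments prescribed by \eqref{eq:mellin} at both of the levels $\nu+m-1$ and $\nu+m$. In particular, $w_m$ and $w_{m+1}$ have the same moments at level $\nu+m$. All the $w_m$, for $m$ large, are therefore given by a single vector of Laurent series $\fM_\eta(x)$. It converges on an annulus $r\le|\pi|<1$ and satisfies \eqref{eq:mellin}.

\emph{Step 3: boundedness.} Let $\|x\|$ denote the norm of $x$ in $D_{\nu+m}$. Lemma~\ref{lem:decomp}, applied to \eqref{eq:x} and to each term of \eqref{eq:w}, gives
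\begin{equation}\label{eq:upper}
\|w_m\|\le\rho_\nu^{-c}\cdot\rho_\nu^{-c}\cdot\rho_\nu^{-c-1}\|x\|=\kappa\|x\|.
\end{equation}
The right-hand side is bounded as $m\to\infty$. Hence $\fM_\eta(x)$ has bounded coefficients, and lies in $\Dd(V)$.

Suppose now that $x=\Res_1x$. Only the indices $i\equiv1\bmod p$ then occur. For these, the numbers $\ell(i)$ form a system of representatives of $\Zp$ modulo $p^{m-1}$. So \eqref{eq:w} is itself a decomposition as in Lemma~\ref{lem:decomp}, and
\[
\|w_m\|\ge\rho_\nu^{c+1}\cdot\rho_\nu^{c}\cdot\rho_\nu^{c}\,\|x\|=\kappa^{-1}\|x\|.
\]
Letting $m\to\infty$ gives $\kappa^{-1}|x|\le|\fM_\eta(x)|\le\kappa|x|$. Both norms lie in $p^{\ZZ}\cup\{0\}$, and $\kappa<p$ by \eqref{eq:kappa}. Therefore
\begin{equation}\label{eq:isometry}
|\fM_\eta(x)|=|x|\qquad\text{if }x=\Res_1x .
\end{equation}

\emph{Step 4: equivariance.} We have $\sigma_ax=\sum_i(1+\pi)^{ai}\varphi^m(\sigma_ax_i)$. Using the representatives $aS_m$ in \eqref{eq:local}, we find
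\begin{align*}
\langle\fM_\eta(\sigma_ax),P\rangle_n
&=\sum_{i\in S_m}\theta(ai)\,\sigma_i^{-1}\bigl\langle x_i,P(\ell(a)+\ell(i+p^my))\bigr\rangle_k\\
&=\bigl\langle\eta(a)(1+\pi)^{\ell(a)}\fM_\eta(x),P\bigr\rangle_n .
\end{align*}
This proves (a).

If $x$ is $\eta$-isotypic, then $x=\sum_{\delta\in\mu_{p-1}}\eta(\delta)^{-1}\sigma_\delta(\Res_1x)$ and $|x|=|\Res_1x|$. By (a), we have $\fM_\eta(x)=(p-1)\fM_\eta(\Res_1x)$. So (b) follows from \eqref{eq:isometry}.
\end{proof}

\subsection{The Coleman isomorphism}\label{S:coleman}

\begin{defn}
For $z\in\HIw(T)^\eta\subset\Dd(T)^{\psi=1}$, we put
\[
\col_T^\eta(z)=\fM_\eta\bigl((1-\varphi)z\bigr).
\]
\end{defn}

By Proposition~\ref{prop:mellin}(b), this element lies in $\Dd(T)$. Formula \eqref{eq:mellin} shows that $\col_T^\eta$ is functorial in $T$ and independent of the basis and of $\nu$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We first check linearity. Proposition~\ref{prop:mellin}(a) gives it for the group ring $\Zp[\Gamma]$. For $\lambda\in\Lambda$, the element $\lambda z$ is the limit of the Riemann sums for $\int_\Gamma\sigma(z)\,d\lambda(\sigma)$. These sums converge for $|\cdot|_{\rho_{n_0}}$, by continuity of the action of $\Gamma$. Their coefficients lie in $\Zp$, so they converge to the same limit in the weak topology of $\DD(T)$ and in every $D_n$. By \eqref{eq:upper}, we may pass to the limit. Thus $\col_T^\eta$ is $\Zp[[\pi]]$-linear.

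For (ii), take $P=1$ and $x=(1-\varphi)z$ in \eqref{eq:mellin}. By (F3) and (F4),
\[
\langle x,1\rangle_{n+1}=p^{n+1}\exp^*(z_{n+1})-\ev_n(z).
\]
The term $\ev_n(z)$ is defined over $\QQ_{p,n}$. It contributes nothing to the sum, because $\theta_{\eta,n}$ has conductor $p^{n+1}$. What remains is $\cE_{\eta,n}(z)$. The bound on $n$ does not depend on $z$, since all $z$ converge on a common annulus.

For (i), write $H=\HIw(T)^\eta$. Since $\DD(T)^{\psi=1}$ is saturated in $\DD(T)$, the module $H/p$ injects into $\DD(T)/p$. Suppose that $p$ divides $\col_T^\eta(z)$. By Proposition~\ref{prop:mellin}(b), $p$ divides $(1-\varphi)z$. So the image of $z$ lies in the finite group $(\DD(T)/p)^{\varphi=1}$. Hence $\col_T^\eta$ has finite kernel modulo $p$, and
\[
(H/p)[1/\pi]\longrightarrow\Dd(T)/p
\]
is injective. Over $\mathbb F_p((\pi))$, the source has dimension at least $d$ by (F2), and the target has dimension $d$. So this map is bijective.

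By Nakayama's lemma, $\Ad\otimes H\to\Dd(T)$ is surjective. Since the target is free, the kernel is a direct summand. This summand is zero modulo $p$, and so it is zero.
\end{proof}

\section{Applications}

\subsection{A rigidity lemma}
Let $W$ be a lattice in any $p$-adic representation of $G_{\Qp}$. The specialization $\vartheta_n(x)\in\Cp\otimes W$ of $x\in\Dd(W)$ is obtained by applying $\varphi^{-n}$ and then Fontaine's map to $\Cp$; see \cite[\S5.1]{Be1}. The maps $\vartheta_n$ are Galois equivariant, are compatible with tensor products and $\Hom$, and satisfy $\vartheta_{n+1}\circ\varphi=\vartheta_n$. For $n$ large, they send a given basis of $\Dd(W)$ to a basis of $\Cp\otimes W$.

The following argument is modelled on Berger's treatment of universal norms \cite{Be4}.

\begin{lemma}\label{lem:rigid}
Let $Y\subset\Cp\otimes W$ be a Galois-stable $\Cp$-subspace. Then
\[
\{x\in\Dd(W):\ \vartheta_n(x)\in Y\text{ for all large }n\}=\Dd(W\cap Y).
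\]
\end{lemma}

\begin{proof}
Let $D'$ be the left-hand side. It contains $\Dd(W\cap Y)$. It is a saturated $\Ad$-submodule of $\Dd(W)$, stable under $\varphi$ and $\Gamma$. The determinants of $\varphi$ on $D'$ and on the quotient multiply to a unit, so $D'$ is \'etale.

By Fontaine's equivalence, the completion of $D'$ is $\DD(W')$ for a saturated subrepresentation $W'\subset W$. Comparing ranks gives $D'=\Dd(W')$. For $n$ large, the specializations of a basis of $D'$ span $\Cp\otimes W'$ and lie in $Y$. Hence $W'\subset Y$.
\end{proof}

\subsection{Points of formal groups}\label{S:formal}
Let $T_\cF$ be the Tate module of $\cF_{\Cp}$, that is, the representation of $G_{\Qp}$ induced from $T_p(\cF)$. Its Cartier dual $T_\cF^*(1)$ satisfies (H.dR). Put $H_\cF=\HIw(T_\cF^*(1))$, and let $\Gamma_n$ be the kernel of $\Gamma\to G_n$.

We use two published results.
\begin{itemize}
\item Coates and Greenberg \cite[\S3]{CG} proved that $H^1(K(\mu_{p^\infty}),\cF(\overline{\mathfrak m}))=0$, where $\overline{\mathfrak m}$ is the maximal ideal of $\cO_{\overline K}$. By the Kummer sequence and local Tate duality, this gives
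\begin{equation}\label{eq:CG}
H_\cF=\Hom_{\Zp}(M(\cF),\Zp).
\end{equation}
\item The functor sending a $p$-divisible group over $\cO_{\Cp}$ to its Tate module, together with the Hodge--Tate filtration, is fully faithful. This is due to Fargues; see \cite[Theorem~B]{SW}.
\end{itemize}

For a character $\theta$ of $\Gamma$ of finite order, let $H_\cF[\theta]\subset H_\cF$ be the annihilator of the $\theta^{-1}$-eigenspace of $M(\cF)\otimes\overline\QQ_p$. It depends only on the Galois orbit of $\theta$. The Bloch--Kato exponential agrees with the exponential of $\cF$ \cite[3.10.1]{BK}, and $\exp^*$ is its transpose. Therefore
\begin{equation}\label{eq:annihilator}
z\in H_\cF[\theta_{\eta,n}]\iff\cE_{\eta,n}(z)=0 .
\end{equation}

\begin{lemma}\label{lem:transpose}
Transposition identifies $\Hom_\Gamma(M(\cF),M(\cG))$ with the module of $\Lambda$-linear maps $f:H_\cG\to H_\cF$ such that $f(H_\cG[\theta])\subset H_\cF[\theta]$ for every $\theta$.
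\end{lemma}

\begin{proof}
Let $n\ge1$, and let $B$ be the torsion subgroup of $\bigcup_m\cF(\mathfrak m_m)$. It is cofinitely generated and has finite $\Gamma_n$-invariants, so $H^1(\Gamma_n,B)$ is finite. Hence $M(\cF)^{\Gamma_n}$ contains the image of $\cF(\mathfrak m_n)$ with finite index, and is free of finite rank over $\Zp$. It is saturated in $M(\cF)^{\Gamma_{n+1}}$, and is therefore a direct summand of $M(\cF)$. By \eqref{eq:CG}, its $\Zp$-dual is $H_\cF/\bigcap_\theta H_\cF[\theta]$, where $\theta$ runs over the characters of $G_n$. The same holds for $\cG$.

A map $f$ as in the statement induces maps on these quotients. Their duals are compatible as $n$ varies, and they define the unique map $M(\cF)\to M(\cG)$ with transpose $f$. Conversely, every transpose satisfies the stated condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put
\[
W=\Hom(T_\cG^*(1),T_\cF^*(1))=\Hom(T_\cF,T_\cG).
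\]
Let $Y\subset\Cp\otimes W$ be the space of maps that preserve the weight one parts. This condition is the same in both descriptions of $W$, because the weight one parts of Cartier duals annihilate each other. By full faithfulness,
\[
W_0:=W\cap Y=\Hom(\cF_{\Cp},\cG_{\Cp}).
\]
Theorem~\ref{thm:A}(i) and flatness give an isomorphism
\begin{equation}\label{eq:homs}
\Ad\otimes\Hom_{\Zp[[\pi]]}(H_\cG^\eta,H_\cF^\eta)\cong\Dd(W),\qquad f\mapsto\tilde f .
\end{equation}

For $n$ large, $\vartheta_n\circ\col^\eta$ identifies the fibre of $H_\cF^\eta$ at $\pi=\zeta_n-1$ with a $\QQ_{p,n}$-form of $\Cp\otimes T_\cF^*(1)$. To see this, choose elements of $H_\cF^\eta$ that map to a basis of $\Dd(T_\cF^*(1))$. They generate $H_\cF^\eta$ up to a torsion module, whose fibre vanishes for $n$ large. By \eqref{eq:annihilator} and Theorem~\ref{thm:A}(ii), the image of $H_\cF[\theta_{\eta,n}]$ in this fibre spans the weight one part. The same holds for $\cG$. Thus, for $n$ large,
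\begin{equation}\label{eq:condition}
f(H_\cG[\theta_{\eta,n}]^\eta)\subset H_\cF[\theta_{\eta,n}]\iff\vartheta_n(\tilde f)\in Y .
\end{equation}
By Lemmas~\ref{lem:rigid} and~\ref{lem:transpose}, every transpose $f$ has $\tilde f\in\Dd(W_0)$. This gives the injection in (i).

Suppose that $K/\Qp$ is unramified, so that all these representations are crystalline. Let $\cQ$ be the fraction field of $\Zp[[\pi]]$, and let $\NN$ denote the Wach module functor. By Proposition~\ref{prop:crystalline}(b) below, the elements $\tilde f$ in \eqref{eq:homs} span $\cQ\cdot\NN(W)$ over $\cQ$. This space contains $\NN(W_0)$. So $\Dd(W_0)[1/p]$ is spanned by elements of the form $\tilde f$.

Each such $f$ satisfies \eqref{eq:condition} for all $n$ larger than some $n_1$. Multiply $f$ by $(1+\pi)^{p^{n_1}}-1$, which is a unit of $\Ad$, and extend it by zero to the other isotypic components. The resulting map satisfies the condition of Lemma~\ref{lem:transpose} for every $\theta$. So the image of the injection has full rank in $\Dd(W_0)$. The image is also saturated: the modules $H_\cF/H_\cF[\theta]$ have no $p$-torsion, so $f$ is a transpose whenever $pf$ is. This completes the proof of (i).

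For (ii), let $f$ be the transpose of an isomorphism. Then $\tilde f\in\Dd(W_0)$ is an isomorphism of $\Ad$-modules. Modulo $p$, it gives an element of $W_0\otimes\mathbb F_p((\pi))^{\mathrm{sep}}$ with non-zero determinant. Hence the determinant, as a polynomial function on $W_0$, is non-zero modulo $p$. It therefore takes a unit value on $W_0\otimes\cO$, where $\cO$ is the ring of integers of some finite unramified extension of $\Qp$.

Let $r$ be the degree of this extension. We obtain a homomorphism $\cF_{\Cp}^r\to\cG_{\Cp}^r$ that is bijective on Tate modules. The two formal groups have the same dimension, since $M(\cF)^\Gamma$ and $M(\cG)^\Gamma$ have the same rank. So this homomorphism identifies the Hodge--Tate filtrations, and it is an isomorphism. Finally, $p$-divisible groups over $\cO_{\Cp}$ form an idempotent complete additive category whose endomorphism rings are finite over $\Zp$. The Krull--Schmidt theorem gives $\cF_{\Cp}\cong\cG_{\Cp}$.
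\end{proof}

\begin{remark}
Take $K=\Qp$ and $\cF=\cG$. If $\cF_{\Cp}$ has endomorphism ring $\Zp$, then each isotypic component of $\operatorname{End}_\Gamma(M(\cF))$ has rank one. If $\cF$ comes from an elliptic curve with good reduction and $a_p=0$, the endomorphism ring is $\ZZ_{p^2}$, and $\Dd(\ZZ_{p^2})=\Ad\times\Ad$. The two idempotents are exchanged by $\varphi$ and separate the even layers from the odd ones. Thus the plus/minus decomposition of \cite{Ko} reflects formal complex multiplication.
\end{remark}

\subsection{Bounded $p$-adic $L$-functions}\label{S:L}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Kato \cite[Theorem~12.5]{Ka} constructed a class whose localization $z\in\HIw(T_p(E))[1/p]$ satisfies
\[
\sum_{\sigma\in G_n}\theta(\sigma)\,\sigma(\exp^*z_n)=\frac{L(E,\theta,1)}{\Omega^{\theta(-1)}}\,\omega
\]
for every $\theta$ of large conductor $p^n$. This requires no hypothesis on the reduction at $p$. Let $L_p^\eta(E)$ be the image under $\col^\eta$ of the $\eta$-component of $z$. Then (i) follows from Theorem~\ref{thm:A}(ii).

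Consider the map
\[
\ev:\Dd(V)\longrightarrow\mathcal S,\qquad x\longmapsto(\ev_n(x)/\omega)_n .
\]
By (F3), it is $\Bd$-linear and commutes with $\varphi$ and $\Gamma$. It sends $L=L_p^\eta(E)$ to $\mathbf a$.

Let $D'$ be the $\Bd$-span of the elements $\varphi^j(L)$, for $j\ge0$. Its dimension is at most $2$, so it is spanned by $L$ and $\varphi(L)$. Since the matrix of $\varphi$ is invertible, $\varphi$ preserves linear independence. Hence $\varphi(D')$ spans $D'$, and
\[
L=u\,\varphi(L)+v\,\varphi^2(L)
\]
for some $u,v\in\Bd$. Applying $\ev$ gives (ii).

Suppose that $E$ is potentially supersingular. Then $V$ is irreducible as a representation of $G_{\Qp}$, since over a finite extension it is crystalline with non-integral slopes. So $V$ meets the weight one part of $\Cp\otimes V$ trivially. By Lemma~\ref{lem:rigid}, $\ev$ is injective. This proves uniqueness.

By Rohrlich \cite{Ro}, $L(E,\theta,1)\neq0$ for all but finitely many $\theta$ of $p$-power conductor. Hence $L\ne0$. Since $\Dd(V)$ is irreducible, $L$ generates it as a $(\varphi,\Gamma)$-module. So $\ev$ identifies $\Dd(V)$ with the module generated by $\mathbf a$.
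\end{proof}

\begin{remark}
Let $A$ be an abelian variety over a number field $F$, and put $g=[F:\QQ]\dim A$. Let $T$ be the restriction to $G_{\Qp}$ of the representation induced from $T_p(A)$. For $z_1,\dots,z_g\in\HIw(T)^\eta$, the element
\[
\col^\eta_T(z_1)\wedge\dots\wedge\col^\eta_T(z_g)\in\Dd(\textstyle\bigwedge^gT)
\]
interpolates the determinants $\cE_{\eta,n}(z_1)\wedge\dots\wedge\cE_{\eta,n}(z_g)$. As in the proof above, these determinants satisfy a linear recurrence over $\Bd$ of order at most $\binom{2g}{g}$. Reciprocity conjectures such as that of \cite[\S3.2]{BL} predict that, for suitable global classes, they are the normalized twisted $L$-values of $A$. Whenever such classes exist, we obtain an integral $p$-adic $L$-function for $A$, with no condition at $p$.
\end{remark}

\appendix

\section{Comparison with the crystalline theory}\label{app}

Assume that $V$ is crystalline and satisfies (H.dR). Let $\mathcal H$ be the ring of analytic functions on the open unit disc, and let $\cQ$ be the fraction field of $\Zp[[\pi]]$. We recall some properties of Wach modules from \cite{Be3} and \cite[Appendix~A]{Be2}. The functor $\NN$ commutes with tensor products and duals. The module $\NN(V)$ is free of rank $d$ over $\Zp[[\pi]][1/p]$ and spans $\Dd(V)$. It is contained in $\mathcal H\otimes\Dcris(V)$, and it spans that module after inverting $t$. Finally, $\HIw(T)\subset\pi^{-1}\NN(V)$, so that $\HIw(T)[1/p]/\NN(V)^{\psi=1}$ has finite dimension over $\Qp$.

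For $z\in\NN(V)^{\psi=1}$, write $(1-\varphi)z=\sum_jf_j\otimes v_j$, where $(v_j)$ is a basis of $\Dcris(V)$. Each $f_j$ is the Amice transform of a distribution $\mu_j$ on $\Zp^\times$. By \cite[Definition~3.4]{LLZ}, the $\eta$-component of Perrin-Riou's regulator is
\[
\mathcal L_V^\eta(z)=\sum_j\Bigl(\int\eta(y)(1+\pi)^{\ell(y)}\,d\mu_j(y)\Bigr)\otimes v_j .
\]

\begin{proposition}\label{prop:crystalline}\leavevmode
\begin{itemize}
\item[(a)] On the $\eta$-component of $\NN(V)^{\psi=1}$, we have $\col_T^\eta=(1\otimes\varphi^{-1})\circ\mathcal L_V^\eta$.
\item[(b)] The image of $\col_T^\eta$ spans $\cQ\cdot\NN(V)$ over $\cQ$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\iota_n(f\otimes v)=\iota_n(f)\otimes\varphi^{-n}(v)$. Put $x=(1-\varphi)z$. The uniqueness in Lemma~\ref{lem:moments} gives, for $F\in\mathcal A$,
\[
\langle x,F\rangle_{n+1}=\sum_j\Bigl(\int\zeta_{n+1}^yF(y)\,d\mu_j(y)\Bigr)\varphi^{-n-1}(v_j).
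\]
So \eqref{eq:mellin} becomes
\[
\langle\col_T^\eta(z),P\rangle_n=\sum_j\Bigl(\int\theta_{\eta,n}(y)P(\ell(y))\,d\mu_j(y)\Bigr)\varphi^{-n-1}(v_j).
\]
These are the moments of $(1\otimes\varphi^{-1})\mathcal L_V^\eta(z)$ at level $n$. This proves (a).

By (a), the coordinates of $\col_T^\eta(z)$ in a basis of $\NN(V)$ lie in $\Bd\cap\mathcal H[1/t]$. Such a function has only finitely many poles in the open unit disc. After multiplication by a polynomial, it becomes a bounded power series. So it lies in $\cQ$. Part (b) now follows from Theorem~\ref{thm:A}(i).
\end{proof}

\begin{remark}
Suppose that $T$ satisfies the hypotheses of \cite{BL} over $\Qp$, and take $\gamma=\sigma_{\exp p}$ there. B\"uy\"ukboduk and Lei factor the regulator as $(v_1\ \cdots\ v_d)\,M_T$ times a column of signed Coleman maps. In their Appendix~A, they construct a basis $(v_1\ \cdots\ v_d)\,M_T'$ of the Wach module. Their defining products show that $M_T=C_\varphi M_T'$ once $\gamma-1$ is replaced by $\pi$, where $C_\varphi$ is the matrix of $\varphi$ on $\Dcris(V)$. By Proposition~\ref{prop:crystalline}(a), their signed Coleman maps are the coordinates of $\col_T^\eta$ in that basis.
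\end{remark}

\begin{remark}
Let $V$ be crystalline with arbitrary Hodge--Tate weights $h_1,\dots,h_d\ge0$. By \cite{PR} and \cite{Co1}, the determinant of $\mathcal L_V^\eta$ is
\[
\prod_i\ \prod_{0\le j<h_i}(t/p-j)
\]
up to an element of $\cQ^\times$. For $n$ large, it vanishes at $\zeta_n-1$ to order $\#\{i:h_i>0\}$. On the other hand, by (F3), the determinant of $d$ elements of $\Dd(V)$, computed in a basis of $\Dcris(V)$, vanishes there to order at least $\sum_ih_i$. So $(1\otimes\varphi^{-1})\circ\mathcal L_V^\eta$ takes values in $\Dd(V)$ if and only if every $h_i$ is $0$ or $1$.
\end{remark}

\end{document}
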